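\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,tikz}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{fact}[thm]{Fact}
\newtheorem{ex}[thm]{Example}
\newtheorem{prob}[thm]{Problem}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}\newcommand{\cW}{\mathcal W}\newcommand{\cF}{\mathcal F}
\newcommand{\fA}{\mathfrak A}\newcommand{\fB}{\mathfrak B}
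\newcommand{\sH}{\mathsf H}\newcommand{\bbC}{\mathbb C}
\newcommand{\vt}{\mathbin{\bar\otimes}}

\begin{document}
\title{Chiral topological order in gapped spin systems from conformal nets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The categorical theories of symmetry enrichment and anyon condensation presuppose that the phases they describe exist on the lattice.
For chiral phases, this is known rigorously in very few cases.
We show that for every completely rational conformal net $\cA$, there is a translation invariant, finite range Hamiltonian for finite dimensional spins on the square lattice whose unique translation invariant ground state is gapped and has anyon theory $\Rep(\cA)$.
This includes the chiral Fibonacci theory, all $\mathrm{SU}(N)_k$, and all abelian anyon theories.
Any compact group of automorphisms of $\cA$ can be realized as an on-site symmetry.
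We first use the split property to build a commuting projector model with infinite dimensional sites whose edge is exactly $\cA$, and we then show that the sites can be truncated without closing the gap or changing the anyons.
\end{abstract}

\section{Introduction}

A topological order in two dimensions is commonly specified by a unitary modular tensor category (UMTC) $\cC$ \cite{Kit}, and much of its physics can then be worked out without a Hamiltonian.
For example, Bischoff, Jones, Lu, and Penneys \cite{BJLP} determine when a finite symmetry group $G$ can survive the condensation of a connected \'etale algebra $A\in\cC$.
The algebra must be $G$-stable, and an exact sequence
\begin{equation}\label{eq:SES}
1\to\Aut_\cC(A)\to\Aut_{\cC^G}(I(A))\to G\to1
\end{equation}
must split.
They also show that the same criterion governs extensions of symmetries of conformal nets.
Such rules are meant to hold in every microscopic realization of the phases involved.
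This leaves a more basic question: \emph{do these phases have a microscopic realization at all?}

When $\cC$ is a Drinfeld center, the Levin--Wen models provide one \cite{LW}, and their anyons have been computed rigorously \cite{BK}.
In the chiral case, it has been expected since \cite{MR} that every unitary rational chiral conformal field theory is the edge of a gapped phase with the same UMTC.
The evidence comes from trial wave functions \cite{KL,MR} and coupled wire constructions \cite{TK,Mong}, which do not prove a gap for a spin system.
Kitaev's honeycomb model \cite{Kit} is solvable because it reduces to free fermions.
Sopenko \cite{Sop} constructs lattice states with infinite dimensional sites from vertex operator algebras, but not gapped Hamiltonians for them.
Commuting projectors on finite dimensional spins, the main source of provable gaps, are expected never to be chiral; see \cite{KF,HJJY,KLH} for results in this direction.
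To our knowledge, no finite range spin Hamiltonian had been proved to be gapped with, say, the chiral Fibonacci theory as its anyon theory.

In this article, we answer the question for every UMTC which comes from a conformal net.
The terms in the following theorem have their standard infinite volume meanings, recalled in \S\ref{sec:Lattice}.

\begin{thmalpha}\label{thm:A}
Let $\cA$ be a completely rational conformal net.
There are $d<\infty$ and an operator $0\le h\le1$ on $(\bbC^d)^{\otimes4}$ such that the Hamiltonian $\sum_vh_v$, with one copy of $h$ on each $2\times2$ block of a square lattice of $d$-level spins, has the following properties.
\begin{enumerate}[(1)]
\item It has exactly one translation invariant ground state $\omega_d$. This state is pure and has gap at least $1/3$.
\item The state $\omega_d$ satisfies approximate Haag duality, each of its superselection sectors is a direct sum of irreducible ones, and its anyon theory is unitarily braided equivalent to $\Rep(\cA)$.
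\item Given a compact group $G\subset\Aut(\cA)$, the model can be chosen with an on-site $G$-symmetry such that the equivalence in (2) intertwines the categorical actions of $G$.
\end{enumerate}
\end{thmalpha}

The proof has two steps.
First, we place at each site a circle carrying the vacuum representation $H_0$ of $\cA$.
The split property lets us reconnect neighboring circles where they face each other, \emph{without changing the Hilbert space}.
After all reconnections, the same operators describe one circle around each corner $v$, and we let $P_v$ project this circle onto its vacuum vector.
\[
\begin{tikzpicture}[baseline=-.1cm,scale=.8]
\foreach \x in {-1,0} \foreach \y in {-1,0}
  \draw[thick,rounded corners=6pt] (\x+.1,\y+.1) rectangle (\x+.9,\y+.9);
\draw[->] (1.5,0)--(2.5,0);
\draw[thick,rounded corners=6pt] (3.1,-.9) rectangle (4.9,.9);
\draw[thick] (4,0) circle (.33);
\node at (4,0) {\scriptsize $v$};
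\end{tikzpicture}
\]

\begin{thmalpha}\label{thm:B}
The $P_v$ are commuting projections, each acting on four sites.
On any disk, their joint range is the vacuum representation of a copy of $\cA$ acting locally along the boundary.
On the plane, there is a unique state $\omega$ with $\omega(P_v)=1$ for all $v$.
It satisfies Haag duality up to bounded spread, and its anyon theory is $\Rep(\cA)$.
\end{thmalpha}

Second, we cut each site down by a finite rank projection $Q$.
This is not a small perturbation in norm, and the truncated terms need not commute.
However, they are close in norm to \emph{another} frustration free Hamiltonian with ground state $\omega$.
This gives a general truncation theorem.
We write $Q_v$ for $Q^{\otimes4}$ on the support of $P_v$.

\begin{thmalpha}\label{thm:C}
Let $P_v$ be translation invariant commuting projections on the $2\times2$ blocks of a lattice with separable, infinite dimensional sites.
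Suppose a locally normal state $\omega$ satisfies $\omega(P_v)=1$ and the local topological order condition \eqref{eq:LTO}.
If a finite rank projection $Q$ is sufficiently close to $1$ in the strong topology, then
\[
h_v:=1-Q_vP_vQ_v,
\]
restricted to the spins $\operatorname{ran}Q$, satisfies (1) of Theorem \ref{thm:A}.
Moreover, $\omega_d$ tensored with a product state of ancillas equals $\omega\circ\alpha$ for a quasi-local automorphism $\alpha$.
\end{thmalpha}

The picture of reconnecting chiral loops comes from the Chalker--Coddington network model \cite{CC}, and we implement it using \cite{DL,KLM,BDH}.
Infinite dimensional sites were used to evade no-go theorems in \cite{DW}.
Closest to Theorem \ref{thm:B} is the work of Jones, Sopenko, and Thorngren \cite{JST}, which to our understanding produces invertible states with infinite dimensional sites from holomorphic nets; we claim no novelty for Theorem \ref{thm:B} when there are no anyons.
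Reading off the bulk from a boundary net follows the philosophy of \cite{JNPW}; compare also \cite{NPW}.
The stability argument in Theorem \ref{thm:C} is that of \cite{BH,MZ}, which we repeat because we need constants independent of the dimension of the sites.

We construct the commuting projector model in \S\ref{sec:Model} and find its anyons in \S\ref{sec:Anyons}.
Theorems \ref{thm:C} and \ref{thm:A} are proved in \S\ref{sec:Truncation}.
In \S\ref{sec:Examples}, we give examples and realize the symmetric condensed phases which \cite{BJLP} obtain from conformal nets.
We do not estimate $d$, and we say nothing about UMTCs which are not known to come from a net.

\section{Conformal nets and anyons on the lattice}

\subsection{Conformal nets}

Throughout, $\cA$ is a diffeomorphism covariant conformal net which is completely rational, i.e., split, strongly additive, and of finite $\mu$-index \cite{KLM}.
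We assume $\cA\ne\bbC$, since otherwise a product state proves Theorem \ref{thm:A}.

We use the coordinate free language of \cite{BDH}; see \S4 there for the translation.
All 1-manifolds are oriented, and intervals are compact.
Each interval $I$ has a type III factor $\cA(I)$, embeddings of intervals induce normal inclusions, and orientation reversing diffeomorphisms induce anti-isomorphisms.
A \emph{representation} of a closed 1-manifold $M$ is a family of normal unital representations $\pi_I$ of the $\cA(I)$, $I\subset M$, on one separable Hilbert space, which are compatible with inclusions and commute when the intervals have disjoint interiors.
For an interval $I$ in a circle, $I'$ is the closure of its complement.

\begin{fact}[\cite{KLM,BDH}]\label{fact:Nets}
\mbox{}
\begin{enumerate}[(N1)]
\item If finitely many subintervals cover $I$, their algebras generate $\cA(I)$.
\item Each circle $S$ has an irreducible vacuum representation $H_0(S)$, in which $\cA(I)'=\cA(I')$.
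Given a reflection of $S$ exchanging $I$ and $I'$, we have $H_0(S)\cong L^2\cA(I)$, where $\cA(I')$ acts on the right through the reflection.
\item If $I_1,I_2\subset M$ are disjoint, then $\pi_{I_1}$ and $\pi_{I_2}$ combine to a normal representation $\pi_{I_1}\otimes\pi_{I_2}$ of $\cA(I_1)\vt\cA(I_2)$. This is the split property.
\item Compatible, commuting $\pi_I$ which are given only for intervals below some fixed length extend uniquely to a representation \cite[Lem.~1.9]{BDH}.
\item Every representation of a circle $S$ is a direct sum of irreducibles $H_a(S)$, where $a$ runs over the simple objects of the UMTC $\Rep(\cA)$ and $0$ labels the unit.
\item Identify disjoint intervals $I_1,I_2$ of a circle $S$ with disjoint intervals of a circle $T$, reversing orientation.
The four remaining arcs form two circles $S_+,S_-$, and as modules for these four arcs,
\[
H_0(T)\boxtimes_{\cA(I_1)\vt\cA(I_2)}H_0(S)\cong\bigoplus_aH_a(S_+)\otimes H_{\bar a}(S_-).
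\]
Here $\boxtimes$ is Connes fusion, the identifications are isometric near the endpoints, and all smooth structures come from arc length \cite[Thm.~9]{KLM}, \cite[Thm.~3.23]{BDH}.
\end{enumerate}
\end{fact}

We also use standard DHR theory.
Given an interval $J$, we may regard the objects of $\Rep(\cA)$ as endomorphisms $\rho$ localized in $J$, with intertwiners in $\cA(J)$.
Any representation $\pi$ of a manifold containing $J$ can be twisted to a representation $\pi\circ\rho$, and on a circle this is fusion with $\rho$.
If $\tilde J$ is another interval and $L\supset J\cup\tilde J$, there is a unitary \emph{transporter} $u\in\cA(L)$ with $\Ad u\circ\rho$ localized in $\tilde J$.
The braiding is $c_{\rho,\sigma}=u^*\rho(u)$, where $u$ transports $\sigma$ off $J$ to a fixed side.

Automorphisms of $\cA$ fix the vacuum vector and commute with diffeomorphisms \cite{CW}.
Hence they act compatibly on all $\cA(I)$ and $H_0(S)$.

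\subsection{Anyons on the lattice}\label{sec:Lattice}

\begin{nota}
The \emph{sites} are the unit squares tiling the plane, and the \emph{vertices} are their corners.
We write $B_r(v)$ for the square block of $(2r+2)^2$ sites centered at the vertex $v$.
Each site carries a separable Hilbert space.
For a finite set $X$ of sites, $\cH_X$ is the tensor product and $\fA(X):=B(\cH_X)$.
For infinite $X$ we take the norm closure of the union, and $\fA$ is the algebra of the plane.

Given a pure, locally normal state $\omega$, we identify $\fA$ with its image in the GNS representation $(\cH,\Omega)$, called the \emph{vacuum}, and set $\cR(X):=\fA(X)''$.
This is a hyperfinite factor, so averaging over unitaries gives
\begin{equation}\label{eq:Average}
\dist(y,\cR(X)')\le\sup\{\|[y,x]\|:x\in\fA(X),\ \|x\|\le1\}.
\end{equation}
We write $M\subset_\delta N$ if each $x\in M$ is within $\delta\|x\|$ of $N$.
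\end{nota}

A ground state $\omega$ of $\sum h_v$ has \emph{gap at least} $\gamma$ if, for all local $x$,
\begin{equation}\label{eq:Gap}
\sum_v\omega(x^*[h_v,x])\ge\gamma\big(\omega(x^*x)-|\omega(x)|^2\big).
\end{equation}

A \emph{cone} $\Lambda$ is the set of sites with centers in a planar sector of opening angle in $(0,2\pi)$.
We write $\Lambda[\beta,t]$ for the cone obtained by widening it by $\beta$ on each side and moving the apex back by $t$.

\begin{defn}
The state has \emph{Haag duality up to bounded spread} if $\cR(\Lambda^c)'\subset\cR(\Lambda[0,R])$ for some $R$ depending only on the opening angle.
It has \emph{approximate Haag duality} \cite{Oga} if for all $\Lambda$ and small $\beta>0$ there are $R$ and a unitary $u$ with $u\cR(\Lambda^c)'u^*\subset\cR(\Lambda[\beta,R])$, such that for each $\beta'>\beta$, the distance from $u$ to the unitaries of $\cR(\Lambda[\beta',t])$ tends to zero as $t\to\infty$.
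Here $R$ and the rate depend only on the angles.
\end{defn}

\begin{defn}
A \emph{sector} is a representation of $\fA$ on a separable Hilbert space whose restriction to each cone algebra $\fA(\Lambda)$ extends normally to $\cR(\Lambda)$.
A sector on $\cH$ is \emph{localized} in $\Lambda$ if it is the identity on $\fA(\Lambda^c)$.
\end{defn}

In all our systems the $\cR(\Lambda)$ are properly infinite.
A nonzero sector is then unitarily equivalent to the vacuum on each cone, which is the usual superselection criterion.

Call a cone \emph{allowed} if its closed arc of directions avoids a fixed small closed arc around the downward direction.
Let $\fB$ be the norm closure of the union of the $\cR(\Lambda)$ over allowed cones.
Fix two kinds of horizontal cones of opening angle $\pi/4$: the cone $\Lambda_+$ opens to the right from $(-10,0)$, and $\Lambda_n$ opens to the left from $(-n,0)$.

\begin{fact}[\cite{Naa,Oga}]
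Suppose the sites are finite dimensional, the $\cR(\Lambda)$ are properly infinite, and approximate Haag duality holds.
Each sector localized in $\Lambda_+$ extends uniquely to an endomorphism of $\fB$ which is normal on allowed cone algebras.
These form a braided $\rm C^*$ tensor category under composition, with braiding
\begin{equation}\label{eq:Braiding}
c_{\rho,\sigma}=\lim_{n\to\infty}V_n^*\rho(V_n),
\end{equation}
where $V_n\in\fB$ are any unitaries with $\Ad V_n\circ\sigma$ localized in $\Lambda_n$.
\end{fact}

The \emph{anyon theory} of the state is the full subcategory of finite direct sums of irreducibles.
Under Haag duality up to bounded spread, we use the same definition for sites of any dimension; the sequence in \eqref{eq:Braiding} is then eventually constant.

\section{A commuting projector model}\label{sec:Model}

\subsection{Surgery on representations}

Our 1-manifolds are built from arcs of unit length.
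An interval is \emph{short} if its length is at most $1/10$.

Fix circles $S_1,S_2$ with unit arcs $I_1\subset S_1$ and $I_2\subset S_2$, called \emph{ports}.
Form the circle $S_1\#S_2$ by deleting the interiors of the ports and inserting two unit arcs, called \emph{bridges}, from the initial point of each port to the terminal point of the other.

By (N3) and the Reeh--Schlieder theorem, the factor $\cA(I_1')\vt\cA(I_2')$ acts on both $H_0(S_1)\otimes H_0(S_2)$ and $H_0(S_1\#S_2)$ with a cyclic and separating vacuum vector.
By uniqueness of the standard form, there is a unique intertwining unitary
\[
U:H_0(S_1)\otimes H_0(S_2)\to H_0(S_1\#S_2)
\]
which preserves the natural positive cones, as in \cite{DL}.
Being unique, it commutes with $\Aut(\cA)$.

Let $L\subset S_1\#S_2$ be a short interval meeting a bridge, and consider the intervals $L_i:=I_i\cup(L\cap I_i')\subset S_i$.
The algebra $U^*\cA(L)U$ commutes with $\cA(L_1')\vt\cA(L_2')$.
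So by (N2), we get a normal embedding
\[
\theta_L:=\Ad U^*:\cA(L)\to\cA(L_1)\vt\cA(L_2).
\]
It involves only neighborhoods of the ports, so we can use it in any other manifold.

\begin{defn}
Let $\pi$ be a representation of a closed 1-manifold $M$ containing two unit arcs $I_1,I_2$ at distance at least $1$.
We identify their neighborhoods with those of the ports above by arc length.
Let $M^\#$ be obtained by replacing the ports by bridges.
For short $L\subset M^\#$, define
\[
\pi^\#_L:=\begin{cases}(\pi_{L_1}\otimes\pi_{L_2})\circ\theta_L&\text{if $L$ meets a bridge,}\\ \pi_L&\text{otherwise.}\end{cases}
\]
We call $\pi\mapsto\pi^\#$ \emph{surgery}.
\end{defn}

\begin{lem}\label{lem:Surgery}
The $\pi_L^\#$ define a representation of $M^\#$ on the same Hilbert space. Moreover:
\begin{enumerate}[(1)]
\item Surgery preserves intertwiners. It commutes with surgery at other ports, and with twisting by an endomorphism localized further than $1/10$ from the ports.
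\item If $M=S\sqcup T$ has one port on each circle, surgery turns $H_0(S)\otimes H_0(T)$ into $H_0(M^\#)$.
\item If $M=S$ is a circle, so that $M^\#=S_+\sqcup S_-$, surgery turns $H_0(S)$ into $\bigoplus_aH_a(S_+)\otimes H_{\bar a}(S_-)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $I_i^+$ be the $1/5$-neighborhood of $I_i$.
On short intervals contained in the $1/5$-neighborhood of the bridges, $\pi^\#$ is $\Ad U^*$ followed by the single homomorphism $\pi_{I_1^+}\otimes\pi_{I_2^+}$.
So for these intervals, compatibility and commutativity are inherited from $H_0(S_1\#S_2)$.
Any other short interval is disjoint from all the $L_i$, so the conditions involving it are inherited from $\pi$.
Now (N4) applies.

Statement (1) holds on short intervals by definition, and thus in general by (N1).
For (2), choose diffeomorphisms $S\cong S_1$ and $T\cong S_2$ extending the given identifications near the ports.
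Then $U$ is the desired isomorphism.

For (3), let $N:=\cA(I_1)\vt\cA(I_2)$.
Choose reflections of the $S_i$ exchanging $I_i$ and $I_i'$ which are isometric near the endpoints.
By (N2), $H_0(S_1)\otimes H_0(S_2)\cong L^2N$, and $U$ becomes a map of right $N$-modules.
Hence
\[
H_0(S)\cong L^2N\boxtimes_NH_0(S)\cong H_0(S_1\#S_2)\boxtimes_NH_0(S).
\]
In $\pi^\#$, an element $x$ of a bridge algebra acts through $U^*xU\in N$, which corresponds to the action of $x$ on the first factor on the right.
The two remaining arcs of $S$ act on the second factor.
So (N6) gives the claimed isomorphism for the algebras of these four arcs, and by (N1) it is an isomorphism of representations.
\end{proof}

\subsection{The Hamiltonian and its ground states}

Give each site $f$ a circle $S_f$ made of eight unit arcs: a port for each side of the square, alternating with a \emph{corner arc} for each corner.
All these circles are oriented the same way in the plane.
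The Hilbert space of the site is $H_0:=H_0(S_f)$.

To \emph{glue} two adjacent sites is to perform surgery at their facing ports, taking the left or lower one as $I_1$.
Let $M_X$ be the result of gluing all adjacent pairs in a set $X$.
For finite $X$, Lemma \ref{lem:Surgery} gives a representation of $M_X$ on $\cH_X$.
The action of an interval $L\subset M_X$ depends only on $L$, so we simply write $\cA(L)\subset\fA$.
By (N1), it is supported on the sites whose arcs or bridges $L$ meets.

A finite set $D$ of sites is a \emph{disk} if the union of its closed squares is homeomorphic to a closed disk.
Let $V(D)$ be its set of interior vertices, and $D^\circ$ the set of its sites not touching the boundary.
The components of $M_D$ are a circle $S_v$ for each $v\in V(D)$, and an outer circle $\partial D$.
The circle $S_v$ acts on $B_0(v)$, and $\partial D$ acts on $D\setminus D^\circ$.
For $D=B_0(v)$, three gluings as in Lemma \ref{lem:Surgery}(2) and one as in (3) give
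\begin{equation}\label{eq:Block}
\cH_{B_0(v)}\cong\bigoplus_aH_{\bar a}(S_v)\otimes H_a(\partial B_0(v)).
\end{equation}

\begin{defn}
Identify each $S_v$ with the standard circle, in a translation invariant way.
By \eqref{eq:Block}, the algebras $\cA(L)$ for $L\subset S_v$ generate $\bigoplus_aB(H_a(S_v))\subset\fA(B_0(v))$.
Let $P_v$ be the element of this algebra which projects onto the vacuum vector of $H_0(S_v)$.
We set $P_D:=\prod_{v\in V(D)}P_v$.
\end{defn}

The $P_v$ commute, since they belong to different components of $M_D$ for large $D$.
They are invariant under the on-site action of $\Aut(\cA)$, since $U$ is equivariant.

\begin{prop}\label{prop:Disk}
For every disk $D$, the representation of $\partial D$ on $P_D\cH_D$ is isomorphic to $H_0(\partial D)$.
\end{prop}
\begin{proof}
First glue along a spanning tree of the adjacency graph of $D$.
By Lemma \ref{lem:Surgery}(2), we obtain a single circle in its vacuum representation.
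The remaining edges form a spanning tree of the planar dual graph, whose nodes are $V(D)$ and the exterior.
Root this tree at the exterior, and glue its edges in order of decreasing distance from the root.
Each such gluing splits one circle $S_v$ off the large circle.
By Lemma \ref{lem:Surgery}(3), the large circle is again in its vacuum representation on the range of $P_v$.
Later gluings involve only the large circle, and at the end it is $\partial D$.
\end{proof}

If $x\in\fA(D^\circ)$, then $P_DxP_D$ commutes with the action of $\partial D$, which is irreducible on $P_D\cH_D$.
Hence it is a scalar multiple of $P_D$, and we define $\omega(x)$ by
\begin{equation}\label{eq:LTO}
P_DxP_D=\omega(x)P_D\qquad\qquad\forall x\in\fA(D^\circ).
\end{equation}
Since $0\ne P_E\le P_D$ for disks $D\subset E$, this consistently defines a locally normal state.
By \eqref{eq:LTO}, it is the only state with $\omega(P_v)=1$ for all $v$, and so it is pure.
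Its cone algebras contain $B(H_0)$, so they are properly infinite.

\subsection{Enlarging a disk, and Haag duality}

Using (N5), we decompose
\[
\cH_D=\bigoplus_aK_a(D)\otimes H_a(\partial D)\qquad\text{and set}\qquad\cM(D):=\bigoplus_aB(K_a(D)).
\]
Thus $\cM(D)$ is the commutant of the boundary circle in $\fA(D)$, and it contains $\fA(D^\circ)$.
By Proposition \ref{prop:Disk}, $P_D$ is a rank one projection on $K_0(D)$.

For disks $D\subset E$, the circles $\partial E$ and $S_v$ for $v\in V(E)\setminus V(D)$ arise by surgery from $\partial D$ and the sites of $E\setminus D$.
So they commute with $\cM(D)$, and in particular $\cM(D)\subset\cM(E)$.
We write $P_{E,D}$ for the product of the $P_v$ over $V(E)\setminus V(D)$.

\begin{lem}\label{lem:Enlarge}
Let $D\subset E$ be disks.
Suppose an interval $L\subset\partial D$ contains the $1/10$-neighborhood of every port of $\partial D$ which is glued in $E$, and $L'$ contains a port.
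\begin{enumerate}[(1)]
\item We have $P_{E,D}K_a(E)\cong K_a(D)$ as $\cM(D)$-modules.
\item The commutant of $\cM(D)$ on $K_0(E)$ is the image of a von Neumann subalgebra $\cW\subset\cM(E)$ contained in $\cA(L)\vt\fA(E\setminus D)$.
\end{enumerate}
\end{lem}
\begin{proof}
Performing the remaining gluings on $H_0(\partial D)\otimes\cH_{E\setminus D}$ gives a representation $\bigoplus_bW_b\otimes H_b(\partial E)$ of $\partial E$.
Let $\cW:=\bigoplus_bB(W_b)$ be its commutant.
Since $L'\subset\partial E$, (N2) shows that $\cW\subset\cA(L)\vt\fA(E\setminus D)$.
The projection $P_{E,D}$ lies in $\cW$, and by Proposition \ref{prop:Disk} for $D$ and for $E$, it is a rank one projection on $W_0$.

Write $H_a(\partial D)=H_0(\partial D)\circ\rho_a$, with $\rho_a$ localized in the interior of $L'$.
This twist does not change the action of $\cA(L)$, and it commutes with the remaining gluings.
Therefore
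\[
\cH_E\cong\bigoplus_{a,b}K_a(D)\otimes W_b\otimes\big(H_b(\partial E)\circ\rho_a\big),
\]
where $\cM(D)$, $\cW$, and $\partial E$ act on the three respective factors.
Applying $P_{E,D}$ gives (1).
The vacuum occurs in $H_b\circ\rho_a$ with multiplicity $\delta_{b=\bar a}$, so $K_0(E)\cong\bigoplus_aK_a(D)\otimes W_{\bar a}$, which gives (2).
\end{proof}

\begin{prop}\label{prop:Haag}
The state $\omega$ satisfies Haag duality up to bounded spread.
\end{prop}
\begin{proof}
Given a cone $\Lambda$, choose a doubly infinite simple lattice path such that the sites on its first side lie in $\Lambda^c$, and those on its second side lie within distance $r$ of $\Lambda$.
Here $r$ depends only on the opening angle.
Exhaust the plane by disks $E_n$, each cut by the path into two disks, and let $D_n$ be the piece on the first side.
Lemma \ref{lem:Enlarge} applies with $L$ running along the path, so the resulting algebra $\cW_n$ is supported within distance $r+2$ of $\Lambda$.

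Let $e_n$ project onto the closure of $\cM(E_n)\Omega$.
Then $e_n\to1$ strongly, and $e_n\cH\cong K_0(E_n)$ since $P_{E_n}\Omega=\Omega$.
If $y\in\cR(\Lambda^c)'$, then $e_nye_n$ commutes with $\cM(D_n)$.
So it equals $y_ne_n$ for some $y_n\in\cW_n$ with $\|y_n\|\le\|y\|$, and $y_n\to y$ weakly.
\end{proof}

\section{The anyons of the commuting projector model}\label{sec:Anyons}

\subsection{Classification of sectors}

Let $o$ be the origin.
Exhaust the plane by rectangles $B_0(o)=D_0\subset D_1\subset\cdots$, each obtained from the last by adding a row or a column.
In any representation of $\fA$, let $q_n$ be the infimum of the $P_v$ for $v\notin V(D_n)$.
We call a locally normal representation on a separable Hilbert space \emph{finitely excited} if $q_n\to1$ strongly.
This does not depend on $o$ or on the exhaustion, and it holds in the vacuum.

Lemma \ref{lem:Enlarge}(1) gives isometries $K_a(D_n)\to K_a(D_{n+1})$.
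The union of the $\cM(D_n)$ is the algebra of all local operators, so
\[
\cH_a:=\varinjlim K_a(D_n)
\]
is a locally normal representation of $\fA$, with $q_n\cH_a=K_a(D_n)$.
It is irreducible, because $\cM(D_n)$ acts on the invariant subspace $K_a(D_n)$ by all bounded operators.
By \eqref{eq:Block},
\begin{equation}\label{eq:Detect}
q_0\cH_a\cong H_{\bar a}(S_o)
\end{equation}
as a representation of $S_o$.
So the $\cH_a$ are nonzero and pairwise inequivalent.

\begin{prop}\label{prop:Sectors}
For a representation of $\fA$ on a separable Hilbert space, the following are equivalent:
(1) it is a sector; (2) it is finitely excited; (3) it is a direct sum of copies of the $\cH_a$.
\end{prop}
\begin{proof}
(1)$\Rightarrow$(2).
Take two overlapping half-planes such that each $B_0(v)$ lies in one of them.
Then $q_n$ is the product of two commuting projections, one from the von Neumann algebra of each half-plane.
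Both increase to $1$ in the vacuum, and hence in any sector by normality.

(2)$\Rightarrow$(3).
As $q_n$ commutes with $\cM(D_n)$, the representation is spanned by unit vectors $\xi$ fixed by some $q_n$ and some rank one projection $p\in B(K_a(D_n))$.
For $m\ge n$, such a $\xi$ is fixed by $pP_{D_m,D_n}$, which is a minimal projection of $\cM(D_m)$ by Lemma \ref{lem:Enlarge}(1).
So $\xi$ defines the same state as a unit vector of $pK_a(D_n)\subset\cH_a$, and it generates a copy of $\cH_a$.

(3)$\Rightarrow$(1).
Given a cone $\Lambda$, choose a vertex $w$ far from $\Lambda$.
The previous implication and \eqref{eq:Detect}, with $w$ in place of $o$, show that $\cH_a$ has a unit vector fixed by all $P_v$ with $v\ne w$.
Each finite subset of $\Lambda$ lies in $D^\circ$ for a disk $D$ with $w\notin V(D)$.
So by \eqref{eq:LTO}, this vector induces $\omega$ on $\fA(\Lambda)$.
The restrictions of $\cH_a$ and $\cH$ to $\fA(\Lambda)$ are thus factor representations with a common subrepresentation, so they are quasi-equivalent.
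\end{proof}

\subsection{Fusion and braiding}

Let $\mathbb H$ be the upper half-plane, and let $\ell$ be the component of $M_{\mathbb H}$ running along the horizontal axis.
Each interval $L\subset\ell$ lies in the boundary of a rectangle, so $\cA(L)\subset\fA$.
Let $J\subset\ell\cap S_o$ be the middle third of a corner arc at $o$, and localize the objects of $\Rep(\cA)$ in $J$.
We choose the common orientation of the site circles so that the braiding of $\Rep(\cA)$ is obtained by transporting to the left along $\ell$.

We extend these endomorphisms from the edge to the bulk, as in $\alpha$-induction \cite{LR}.

\begin{defn}
Let $u_m^\pm$ be transporters along $\ell$ taking $\rho$ to intervals $J_m^\pm$ which tend to infinity on the right ($+$) and on the left ($-$).
For local $x\in\fA$, define
\[
\rho^\pm(x):=(u_m^\pm)^*\,x\,u_m^\pm\qquad\text{for $m$ sufficiently large.}
\]
\end{defn}

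By (N2), an intertwiner between two endomorphisms localized far out on the same side is itself localized far out, so it commutes with $x$.
Hence $\rho^\pm$ is a well-defined, locally normal endomorphism of $\fA$, and each morphism $\rho\to\sigma$ intertwines $\rho^\pm$ and $\sigma^\pm$.
Clearly $\rho^\pm$ extends $\rho$, and it is trivial on sites away from the corresponding half of $\ell$.
If $u$ and $u'$ transport $\rho$ and $\sigma$ to $J_m^\pm$, then $u\rho(u')$ transports $\rho\sigma$ there, so $(\rho\sigma)^\pm=\rho^\pm\sigma^\pm$.
Finally, $(g\rho g^{-1})^\pm=g\rho^\pm g^{-1}$ for $g\in\Aut(\cA)$.

\begin{prop}\label{prop:Functor}
Each $\rho^\pm$ is a sector.
Each of the functors $\rho\mapsto\rho^\pm$ is fully faithful and reaches every irreducible sector up to equivalence.
\end{prop}
\begin{proof}
The transporters commute with the other components of $M_{\mathbb H}$ and with the sites below the axis.
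So $\rho^\pm$ acts on $M_{\mathbb H}$ and on the lower site circles by twisting with $\rho$ at $J$.
By Lemma \ref{lem:Surgery}(1), the same holds after any further gluings.
Thus $\rho^\pm(P_v)=P_v$ for $v\ne o$, while the action of $S_o$ is twisted by $\rho$.

It follows that $\rho^\pm$ is finitely excited, with the same projections $q_n$ as the vacuum $\cH\cong\cH_0$, and that $S_o$ acts on the range of $q_0$ by $H_0(S_o)\circ\rho$.
By Proposition \ref{prop:Sectors} and \eqref{eq:Detect}, $\rho^\pm$ is a sector, and $\cH_{\bar a}$ occurs in it as often as $a$ occurs in $\rho$.
The functor is faithful, so it is full by counting dimensions.
\end{proof}

By normality, the $\rho^\pm$ extend to endomorphisms of $\fB$, compatibly with composition.
The next proposition finishes the proof of Theorem \ref{thm:B}.

\begin{prop}\label{prop:Braiding}
For simple $\sigma$ and every $n$, there is a unitary $V_n\in\fB$ such that $\Ad V_n\circ\sigma^+$ is localized in $\Lambda_n$, and $V_n^*\rho^+(V_n)$ is the braiding $c_{\rho,\sigma}$ of $\Rep(\cA)$ for all $\rho$.
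\end{prop}
\begin{proof}
Let $u$ transport $\sigma$ along $\ell$ to an endomorphism $\kappa$, localized in an interval $\tilde J$ so far to the left that $\kappa^-$ is localized in $\Lambda_n$.
We will swing $\kappa^+=\Ad u\circ\sigma^+$ over to $\kappa^-$ through $\mathbb H$.

Let $u_m^\pm$ transport $\kappa$ to $J_m^\pm$.
Exhaust $\mathbb H$ by rectangles $E_m$ whose boundary circles contain $J_m^\pm$.
In $H_0(\partial E_m)$, the unitary $u_m^-(u_m^+)^*$ commutes with the bottom arc between $J_m^-$ and $J_m^+$.
By (N2), it equals an element $t_m$ of the algebra of the complementary arc, which runs over the top of $E_m$.
Regard $t_m$ as an element of $\fA$, and set
\[
w_m:=(u_m^-)^*\,t_m\,u_m^+\in\fA(E_m).
\]
This acts as $1$ on the range of $P_{E_m}$ by Proposition \ref{prop:Disk}, so $w_m\Omega=\Omega$.
For local $x$ and large $m$, $t_m$ commutes with $x$, so $w_m\kappa^+(x)=\kappa^-(x)w_m$.
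A weak limit point $w\in\cR(\mathbb H)$ of the $w_m$ is therefore an intertwiner $\kappa^+\to\kappa^-$ fixing $\Omega$.
As both sectors are irreducible, $w$ is unitary.

Now $w_m$ is a composite of transporters going once around $\partial E_m$, from $\kappa$ back to $\kappa$.
So it commutes with all intervals of $\partial E_m$ disjoint from $\tilde J$.
It also commutes with the sites outside $E_m$.
By the definition of surgery and (N1), it then commutes with all intervals of $\ell$ disjoint from $\tilde J$, and in particular with the transporters defining $\rho^+$.
Thus $\rho^+(w_m)=w_m$, and $\rho^+(w)=w$ by normality.
For $V_n:=wu$, we get $V_n^*\rho^+(V_n)=u^*\rho(u)=c_{\rho,\sigma}$.
\end{proof}

\section{Passing to finite dimensional spins}\label{sec:Truncation}

\subsection{Truncation and the spectral gap}

Call $x\in\fA$ \emph{$g$-localized at $v$} if $\|x\|\le g(0)$ and $\dist(x,\fA(B_r(v)))\le g(r)$ for all $r$.
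Here $g$ always decays faster than any power.
We use the following consequences of Lieb--Robinson bounds, which hold for separable sites with constants independent of their dimension.

\begin{fact}[{\cite[\S\S3--6]{NSY}; see also \cite{BMNS}}]
\mbox{}
\begin{enumerate}[(Q1)]
\item Self-adjoint contractions $k_v\in\fA(B_1(v))$ generate a dynamics $\tau_t$ with
$\dist(\tau_t(x),\fA(B_r(v)))\le C\|x\|e^{C|t|-r}$ for $x\in\fA(B_1(v))$.
\item Self-adjoint operators $\Gamma_v(s)$, $g$-localized at $v$ and continuous in $s\in[0,1]$, generate automorphisms by $\frac{d}{ds}\alpha_s(x)=-i\sum_v\alpha_s([\Gamma_v(s),x])$.
We call these \emph{quasi-local}.
For $X\subset Y$ and every $k$,
\[
\alpha_s^{\pm1}(\fA(X))\subset_\delta\fA(Y),\qquad\delta=C_{g,k}\sum_{f\in X,\,f'\notin Y}|f-f'|^{-k}.
\]
If a sequence of such generators with the same $g$ converges for each $v$, uniformly in $s$, then the automorphisms converge pointwise in norm.
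\item There is a bounded real function $\varphi_1$, decaying faster than any power, with the following property.
Suppose $\sH(s)=\sH(0)+sV$, with $V$ bounded, has a simple lowest eigenvalue and a gap at least $1/4$ for $0\le s\le s_0$.
Set $\Gamma(s):=\int\varphi_1(t)e^{it\sH(s)}Ve^{-it\sH(s)}dt$.
Then the unitaries defined by $\dot U_s=i\Gamma(s)U_s$ and $U_0=1$ carry the ground state of $\sH(0)$ to that of $\sH(s)$.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $\Pi_r=\Pi_r(v):=P_{B_{r+1}(v)}$, a product of $(2r+3)^2$ of the $P_w$.
Applying \eqref{eq:LTO} to $x^*x$ gives
\begin{equation}\label{eq:Norm}
\|x\Pi_r\|=\|x\Omega\|\qquad\qquad\forall x\in\fA(B_r(v)).
\end{equation}
Also by \eqref{eq:LTO}, the $\Pi_r$ decrease to the projection onto $\Omega$.
So $\sH:=\sum_v(1-P_v)$ has kernel $\bbC\Omega$ in $\cH$ and gap at least $1$.
Below, $C$ denotes universal constants.

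\medskip\noindent\emph{Step 1: a frustration free approximation.}
We have $h_v=Q_v(1-P_v)Q_v+(1-Q_v)$.
Since $\|(1-P_v)\xi\|\le\|(1-P_v)Q_v\xi\|+\|(1-Q_v)\xi\|$, it follows that $h_v\ge\frac12(1-P_v)$.
Let $\epsilon:=\|h_v\Omega\|$, which tends to $0$ as $Q\to1$ by local normality.
Set $h_v^0:=(1-\Pi_0)h_v(1-\Pi_0)$.
By \eqref{eq:Norm} and $\Pi_0\le P_v$,
\[
\|h_v-h_v^0\|\le2\epsilon,\qquad h_v^0\Omega=0,\qquad h_v^0\ge\tfrac12(1-P_v).
\]

\medskip\noindent\emph{Step 2: the spectral flow.}
Fix $n$.
Let $k_v(s):=h_v^0+s(h_v-h_v^0)$ if $|v|_\infty\le n$, and $k_v(s):=1-P_v$ otherwise.
Then $\sH(s):=\sum_vk_v(s)$ is a bounded perturbation of $\sH$, with $\sH(0)\Omega=0$ and $\sH(0)\ge\sH/2$.
Let $\tau^s$ be its dynamics.

Suppose that for all $s\le s_0$ its lowest eigenvalue $E(s)$ is simple, with gap at least $1/4$.
Let $\alpha_s:=\Ad U_s^*$ be as in (Q3).
By (Q1), its generators $\int\varphi_1(t)\tau_t^s(h_v-h_v^0)\,dt$ are $\epsilon g$-localized for a universal $g$.

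Fix a real Schwartz function $\varphi_0$ of integral $1$ with Fourier transform supported in $(-\frac14,\frac14)$, and set $\cF_s(x):=\int\varphi_0(t)\tau_t^s(x)\,dt$.
The gap implies $\alpha_s(\cF_s(x))\Omega=\omega(\alpha_s(x))\Omega$.
Hence the self-adjoint operators
\begin{equation}\label{eq:Phi}
\Phi_v:=\alpha_s(\cF_s(k_v(s)))-\cF_0(k_v(0))-\omega(\alpha_s(k_v(s)))
\end{equation}
annihilate $\Omega$.
For all but finitely many $v$, $P_v$ commutes with every $k_w(s)$, and then $\Phi_v=0$.
The sum of the remaining $k_v(s)$ is fixed by $\cF_s$, so
\begin{equation}\label{eq:Sum}
U_s^*\sH(s)U_s-E(s)=\sH(0)+\sum_v\Phi_v.
\end{equation}

Duhamel's formula and (Q1) give $\|\tau_t^s(x)-\tau_t^0(x)\|\le C\epsilon(1+|t|)^3\|x\|$ for $x\in\fA(B_1(v))$.
Also $\alpha_s$ moves $\cF_s(k_v(s))$ by at most $C\epsilon$, as its generators are $\epsilon g$-localized.
The scalar in \eqref{eq:Phi} is the expectation of the difference of the first two terms, so $\|\Phi_v\|\le C\epsilon$.
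Combining this with (Q1) and (Q2),
\[
\dist(\Phi_v,\fA(B_r(v)))\le\delta_r:=C\min\{\epsilon,(r+1)^{-5}\}.
\]

\medskip\noindent\emph{Step 3: a relative bound.}
Since $\Phi_v\Omega=0$, \eqref{eq:Norm} gives $\|\Phi_v\Pi_r\|\le2\delta_r$.
This also holds for $r=-1$ if we put $\Pi_{-1}:=1$ and $\delta_{-1}:=C\epsilon$.
The projections $e_r:=\Pi_{r-1}-\Pi_r$, $r\ge0$, sum to the projection onto $\Omega^\perp$.
For each of the $2m+1$ pairs $(r,r')$ with maximum $m$, we have $\|e_r\Phi_ve_{r'}\|\le2\delta_{m-1}$ and $e_r,e_{r'}\le1-\Pi_m$.
Therefore
\begin{equation}\label{eq:Relative}
\pm\Phi_v\le\sum_{m\ge0}2(2m+1)\delta_{m-1}\sum_{w\in V(B_{m+1}(v))}(1-P_w).
\end{equation}
Summing over $v$ gives $\pm\sum_v\Phi_v\le\eta\sH$, where $\eta:=\sum_m2(2m+1)(2m+3)^2\delta_{m-1}$ tends to $0$ with $\epsilon$.

Take $\epsilon$ so small that $\eta\le1/6$.
Then \eqref{eq:Sum} is at least $\sH/3$, so the gap is at least $1/3$ for $s\le s_0$.
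Since the spectrum depends continuously on $s$, the set of $s_0\in[0,1]$ satisfying the assumption of Step 2 is open and closed.
It contains $0$, so $\sH(1)$ has gap at least $1/3$ for every $n$.

\medskip\noindent\emph{Step 4: the ground state lives on the truncated spins.}
As $n\to\infty$, (Q1) and (Q2) show that $\alpha_1$ converges to a translation invariant quasi-local automorphism $\alpha$.
It commutes with any on-site symmetry preserving $Q$ and the $P_v$.
The inequality \eqref{eq:Gap} for $\sum h_v$, with $\gamma=1/3$, passes to the limit state $\omega\circ\alpha$.

The copy $Q_f$ of $Q$ at a site $f$ commutes with every $h_v$.
So \eqref{eq:Gap} with $x=Q_f$ shows that $\omega(\alpha(Q_f))\in\{0,1\}$.
Since $1-Q_f\le h_v$ for $f\in B_0(v)$ and $\|\alpha(Q_f)-Q_f\|\le C\epsilon$, the value is $1$ for small $\epsilon$.

Factor each site as $\operatorname{ran}Q\otimes K$ so that $Q=1\otimes|0\rangle\langle0|$, and let $\nu$ be the product state $|0\rangle$ of the ancillas $K$.
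Then
\begin{equation}\label{eq:Product}
\omega\circ\alpha=\omega_d\otimes\nu
\end{equation}
for a pure, translation invariant state $\omega_d$ of the spins $\operatorname{ran}Q$, which satisfies \eqref{eq:Gap} with $\gamma=1/3$.

\medskip\noindent\emph{Step 5: uniqueness.}
The inequality \eqref{eq:Relative} holds in $\fA$, and at $s=1$ it persists as $n\to\infty$.
Let $\psi$ be a translation invariant state of $\fA$.
For translation invariant $k_v$, we have $\sum_w\psi([k_w,k_v])=0$ by antisymmetry, so energy per site is conserved in translation invariant states.
We may therefore drop $\cF_0$ and $\cF_1$ when we apply $\psi$ to \eqref{eq:Phi}.
This gives
\[
\psi(\alpha(h_v))-\omega(\alpha(h_v))=\psi(h_v^0)+\psi(\Phi_v)\ge\tfrac13\psi(1-P_v).
\]
A translation invariant ground state $\psi_d$ of a finite dimensional spin system minimizes the energy per site \cite[Thm.~6.2.58]{BR}.
For $\psi:=(\psi_d\otimes\nu)\circ\alpha^{-1}$, we thus get $\psi(P_v)=1$.
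So $\psi=\omega$ by \eqref{eq:LTO}, and $\psi_d=\omega_d$.
\end{proof}

\subsection{The anyons of the truncated model}

We apply Theorem \ref{thm:C} to the model of \S\ref{sec:Model}, and transfer its anyons across \eqref{eq:Product}.
For finite dimensional sites, the invariance of the anyon theory under such automorphisms is due to Ogata \cite{Oga}.
Since our ancillas are infinite dimensional, we give a direct argument.

We use a subscript $d$ for objects attached to $\omega_d$.
The factors $\cR_d(\Lambda)$ are properly infinite.
Indeed, otherwise $\omega_d$ would be quasi-equivalent to the trace on $\Lambda$, hence asymptotically equal to it there, hence equal to it by translation invariance, contradicting purity.

The algebras $\tilde\fA(X):=\alpha(\fA(X))$ form a second net on $\cH$.
By \eqref{eq:Product}, we have $\cH=\cH_d\otimes\cK$, where $\cK$ is the infinite tensor product of the ancillas, and
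\[
\tilde\cR(X):=\tilde\fA(X)''=\cR_d(X)\vt B(\cK_X).
\]

Below, $\delta(t)$ denotes functions which tend to $0$ as $t\to\infty$ and depend on the cones only through their angles.
If $\Lambda$ has apex $p$, $f\in\Lambda$, and $f'\notin\Lambda[\beta,t]$, then $|f-f'|\ge c(t+|f-p|+|f'-p|)$, with $c>0$ depending on the angles.
So (Q2) gives
\begin{equation}\label{eq:Near}
\tilde\fA(\Lambda)\subset_{\delta(t)}\fA(\Lambda[\beta,t])\qquad\text{and}\qquad\tilde\fA(\Lambda[\beta,t]^c)\subset_{\delta(t)}\fA(\Lambda^c).
\end{equation}
The same holds with the two nets interchanged, and for their weak closures by Kaplansky's theorem.
In particular, both nets define the same algebra $\fB$.

\begin{lem}\label{lem:NearHaag}
If a contraction $y$ satisfies $\|[y,x]\|\le\gamma\|x\|$ for all $x\in\fA(\Lambda^c)$, or for all $x\in\tilde\fA(\Lambda^c)$, then $y$ is within $C\gamma+\delta(t)$ of both $\cR(\Lambda[\beta,t])$ and $\tilde\cR(\Lambda[\beta,t])$.
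Moreover, $\omega_d$ has approximate Haag duality.
\end{lem}
\begin{proof}
In either case, \eqref{eq:Near} and \eqref{eq:Average} place $y$ within $C\gamma+\delta(t)$ of $\cR(\Lambda[\beta/2,t/3]^c)'$.
For large $t$, this algebra lies in $\cR(\Lambda[\beta/2,2t/3])$ by Proposition \ref{prop:Haag}.
Applying \eqref{eq:Near} again proves the first claim.

Taking $y\in\cR_d(\Lambda^c)'\otimes1$ and slicing with $\nu$, we obtain
\begin{equation}\label{eq:NearHaag}
\cR_d(\Lambda^c)'\subset_{\delta(t)}\cR_d(\Lambda[\beta,t]).
\end{equation}
Christensen's theorem \cite[Thm.~4.3]{Chr} states that if $M\subset_\delta N$ are injective von Neumann algebras and $\delta<1/100$, then $uMu^*\subset N$ for some unitary $u\in(M\cup N)''$.
Apply it to \eqref{eq:NearHaag} for one large $t=R$.
The resulting $u$ lies in $\cR_d(\Lambda[\beta,R]^c)'$.
So \eqref{eq:NearHaag} for this larger cone, followed by polar decomposition, gives the required unitary approximations of $u$.
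\end{proof}

\begin{lem}\label{lem:SameSectors}
The two nets have the same sectors.
Up to equivalence, these are exactly the representations $\sigma_d\otimes\mathrm{id}_\cK$, where $\sigma_d$ is a sector of $\omega_d$.
Each $\rho^+$ is normal on $\tilde\cR(\Lambda)$ for allowed $\Lambda$.
\end{lem}
\begin{proof}
A sector of the first net is implemented by a unitary on each $\fA(\Lambda[\beta,t])$.
By \eqref{eq:Near}, on the unit ball of $\tilde\fA(\Lambda)$ it is a uniform limit of unitarily implemented maps, so it extends normally.
The same argument gives the converse and the last claim.

In a sector of the second net, the ancillas of a half-plane and of its complement generate commuting type I factors.
So the Hilbert space factors as $\cH'\otimes\cK$, and the spins act on $\cH'$ by a sector of $\omega_d$.
Conversely, $\sigma_d\otimes\mathrm{id}_\cK$ is clearly a sector.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
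Part (1) follows from Theorem \ref{thm:C}.
The first two claims of (2) follow from Lemmas \ref{lem:NearHaag} and \ref{lem:SameSectors} and Proposition \ref{prop:Sectors}.

\medskip\noindent\emph{The tensor equivalence.}
For each $\rho\in\Rep(\cA)$, use Lemma \ref{lem:SameSectors} to choose a sector $\rho_d$ of $\omega_d$ localized in $\Lambda_+$, and a unitary $T_\rho$ with
\[
\tilde\rho:=\Ad T_\rho\circ\rho^+=\rho_d\otimes\mathrm{id}_\cK.
\]
We make the following observation.
\begin{itemize}
\item[($*$)] If a unitary intertwines a sector localized in $\Lambda$ for the first net with one localized in $\Lambda$ for the second, then it is within $\delta(t)$ of $\cR(\Lambda[\beta,t])$.
\end{itemize}
Indeed, by \eqref{eq:Near} both sectors are within $\delta(t)$ of the identity on the unit ball of $\fA(\Lambda[\beta/2,t/2]^c)$, so Lemma \ref{lem:NearHaag} applies.

In particular, $T_\rho$ is a norm limit of elements of the algebras $\cR(\Lambda_+[\beta,t])$.
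So $\tilde\rho$ is an endomorphism of $\fB$.
By normality, its restriction to $\fB_d\otimes1$ is the canonical extension of $\rho_d$.
Conjugation by the $T_\rho$ turns $\rho\mapsto\rho^+$ into a unitary tensor functor $\rho\mapsto\tilde\rho$.
It sends a morphism $x:\rho\to\sigma$ to $T_\sigma xT_\rho^*$, and its tensorator is $T_{\rho\sigma}(T_\rho\rho^+(T_\sigma))^*$.
These operators intertwine endomorphisms which fix the ancillas, so they lie in $B(\cH_d)\otimes1$.
Thus $\rho\mapsto\rho_d$ is a unitary tensor functor into the anyon theory of $\omega_d$.
It is an equivalence by Proposition \ref{prop:Functor} and Lemma \ref{lem:SameSectors}.

\medskip\noindent\emph{The braiding.}
It suffices to consider simple $\sigma$.
Let $V_n$ be as in Proposition \ref{prop:Braiding}, and let $\tilde V_n\in\fB_d\otimes1$ transport $\sigma_d$ to $\Lambda_n$.
By ($*$), the unitary $Z_n:=\tilde V_nT_\sigma V_n^*$ is within $\delta(n/2)$ of $\cR(\Lambda_n[\beta,n/2])$, and this cone recedes to the left.
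Hence, in norm,
\[
\rho^+(Z_n)-Z_n\to0,\qquad[Z_n,T_\rho]\to0,\qquad V_n^*T_\rho V_n\to\sigma^+(T_\rho),
\]
where the last limit holds because $\Ad V_n\circ\sigma^+$ is localized in $\Lambda_n$.
We calculate
\begin{align*}
\tilde V_n^*\tilde\rho(\tilde V_n)
&=T_\sigma V_n^*\,\big(Z_n^*T_\rho\rho^+(Z_n)\big)\,\rho^+(V_n)\,\rho^+(T_\sigma)^*T_\rho^*\\
&\longrightarrow\big(T_\sigma\sigma^+(T_\rho)\big)\,c_{\rho,\sigma}\,\big(T_\rho\rho^+(T_\sigma)\big)^*.
\end{align*}
By \eqref{eq:Braiding}, this says exactly that our functor is braided.

\medskip\noindent\emph{The symmetry.}
As $G$ is compact, we may take $Q$ to be $G$-invariant, with the vacuum vector in its range.
Then $h_v$ and $\alpha$ commute with $G$.
We check that the ancillas can be split off equivariantly.

The unitary $U$ gives $H_0\otimes H_0\cong H_0$ as representations of $G$.
The invariant subspace of $H_0$ contains the diffeomorphism orbit of the vacuum vector, so it has dimension at least $2$.
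Hence every irreducible occurring in $H_0$ has infinite multiplicity, and so $QH_0\otimes H_0\cong H_0\cong(1-Q)H_0$.
Thus $H_0\cong QH_0\otimes K$ with $K:=\bbC|0\rangle\oplus H_0$ and $Q=1\otimes|0\rangle\langle0|$, as required.

The functor $\rho\mapsto\rho^+$ commutes strictly with conjugation by $G$.
Transporting this structure along the $T_\rho$ gives coherent isomorphisms $T_{g\rho g^{-1}}\,g(T_\rho)^*$ from $g\tilde\rho g^{-1}$ to $\widetilde{g\rho g^{-1}}$.
Once again these commute with the ancillas, so they make $\rho\mapsto\rho_d$ a $G$-equivariant equivalence.
\end{proof}

\section{Examples and application to anyon condensation}\label{sec:Examples}

\begin{ex}
The loop group nets $\mathrm{SU}(N)_k$ are completely rational \cite{Was,Xu}, and so are their finite index extensions \cite{Lon}.
One such extension is $\mathrm{SU}(2)_{28}\subset(G_2)_1$, whose representation category is the Fibonacci category.
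So there is a gapped, finite range spin Hamiltonian with exactly one nontrivial anyon $\tau$, which satisfies $\tau\otimes\tau\cong1\oplus\tau$.
\end{ex}

\begin{ex}
The nets of even positive definite lattices are completely rational and realize every pointed UMTC \cite{DX,Gui}.
So every bosonic abelian anyon theory occurs.
For $\mathrm{SU}(2)_1$ with $G=\mathrm{SO}(3)$, we obtain a gapped, spin rotation invariant model with the semion theory of the Kalmeyer--Laughlin liquid \cite{KL}.
\end{ex}

According to the recent preprint \cite{OAI}, every simple unitary strongly rational vertex operator algebra generates a completely rational net with the same UMTC.
Granting this result, which we have not used, Theorem \ref{thm:A} applies to all of them.

We now return to symmetry breaking from anyon condensation.

\begin{cor}
Let $\cB$ be a completely rational net, $G\subset\Aut(\cB)$ a finite group, and $A\in\cC:=\Rep(\cB)$ a $G$-stable connected \'etale $\rm C^*$ Frobenius algebra.
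Each of the following is the anyon theory, with its categorical $G$-action, of a gapped, finite range spin Hamiltonian with on-site $G$-symmetry:
\begin{enumerate}[(1)]
\item the parent theory $\cC$;
\item for each splitting of \eqref{eq:SES}, the condensed theory $\cC_A^{\rm loc}$, with the action of the extended symmetry determined by that splitting.
\end{enumerate}
\end{cor}
\begin{proof}
For (1), apply Theorem \ref{thm:A} to $\cB$.
The algebra $A$ determines a completely rational extension $\cA\supset\cB$ with $\Rep(\cA)\cong\cC_A^{\rm loc}$; see \cite{LR,Lon} and \cite[\S6]{BJLP}.
By \cite[Prop.~6.3]{BJLP}, splittings of \eqref{eq:SES} correspond to extensions of the action of $G$ from $\cB$ to $\cA$.
Now apply Theorem \ref{thm:A} to $\cA$ with the extended action.
\end{proof}

The corollary realizes the phases on the two sides of a condensation transition, but it does not construct the transition itself.
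The other question we leave open is the following.

\begin{prob}
Can every UMTC be realized by a gapped spin system, without assuming that it comes from a conformal net?
\end{prob}

\end{document}
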